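# Fusion rules are polyhedral exactly in types A and C

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tensor product multiplicities of every simple Lie algebra count lattice points in slices of a polyhedral cone. We prove that the same holds for fusion coefficients if and only if the Lie algebra has type A or C. In these types the level enters through a single linear inequality, and moduli spaces of parabolic bundles have normal toric degenerations in every genus. For all other types we give one uniform counterexample.

## 1. Introduction

Let $G$ be a simple, simply connected complex group with weight lattice $\Lambda$, positive roots $\Phi^+$ and highest root $\theta$. Put $|\lambda|=\langle\lambda,\theta^\vee\rangle$. The fusion coefficient $N_k(\lambda;\mu,\nu)$ is the dimension of the space $\mathcal V_k(\lambda,\mu^*,\nu^*)$ of level $k$ conformal blocks on the three-pointed sphere. It is zero unless all three weights are dominant with $|\cdot|\le k$. The direct sum of these spaces is a multigraded algebra $\mathcal V_{0,3}$.

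**Definition.** A *polyhedral fusion rule* for $G$ is a rational polyhedral cone $\mathcal C\subset\mathbb R^d$ and a homomorphism $\pi:\mathbb Z^d\to\Lambda^3\times\mathbb Z$ such that
$$N_k(\lambda;\mu,\nu)=\#\big(\mathcal C\cap\pi^{-1}(\lambda,\mu,\nu,k)\big)\quad\text{for all }\lambda,\mu,\nu,k.$$

### Previous results

Berenstein and Zelevinsky [BZ] gave such rules for tensor products in all types. Bégin, Cummins and Mathieu sought them for fusion under the name *fusion bases*, and proposed them for $SL_2,SL_3,SL_4$ and $Sp_4$ [BCM, BCLM]; see also Rasmussen–Walton [RW]. Manon [M1] reduced the search for polyhedral Verlinde formulas and normal toric degenerations, for any $G$ and any genus, to $\mathcal V_{0,3}$. He settled $SL_2$ and $SL_3$ [M1, M2].

The strongest result is due to Fei [F], who recently settled $SL_n$ for all $n$, including gluing in every genus. He uses theta bases and Laurent phenomenon algebras. For $n\ge4$ the level enters his rule through three inequalities. I know of no earlier rule for $Sp_{2r}$ with $r\ge3$, and of no earlier impossibility result.

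### New results

**Theorem 1.** $G$ has a polyhedral fusion rule if and only if $G$ is isomorphic to $SL_n$ or $Sp_{2r}$.

This combines the next two theorems.

**Theorem 2.** Let $G=SL_n$ or $Sp_{2r}$. There is a rational polyhedral cone $\mathcal C_0\subset\mathbb R^{\Phi^+}\times\Lambda_{\mathbb R}^2$ such that
$$N_k(\lambda;\mu,\nu)=\#\Big\{a\in\mathbb Z^{\Phi^+}:\ (a,\mu,\nu)\in\mathcal C_0,\ \ \sum_\beta a_\beta\beta=\mu+\nu-\lambda,\ \ a_\theta\le k-|\lambda|\Big\}.$$
The algebra $\mathcal V_{0,3}$ has a flat degeneration, preserving weights and level, to a normal Gorenstein affine semigroup algebra.

**Theorem 3.** Let $G$ have type $B_r$ ($r\ge3$), $D_r$ ($r\ge4$), $E_6,E_7,E_8,F_4$ or $G_2$. Let $\alpha$ be the unique simple root not orthogonal to $\theta$. For every integer $t\ge0$,
$$N_{12t}\big(t(6\theta-2\alpha);\,6t\theta,\,5t\theta\big)=\begin{cases}t/2+1,&t\text{ even},\\ (t-1)/2,&t\text{ odd}.\end{cases}$$
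This function does not count the lattice points in the dilates of any convex set, in any dimension.

Theorem 3 and the symplectic case of Theorem 2 are new. In type A, Theorem 2 gives a different and short proof of Fei's existence result, with one level inequality in place of three.

Now let $\Sigma$ be a smooth $m$-pointed curve of genus $g$, with $2g-2+m>0$. Then $X=\operatorname{Proj}\bigoplus_t\mathcal V_{tk}(\Sigma,t\vec\lambda)$ is the moduli space of semistable parabolic $G$-bundles with weights $\vec\lambda/k$.

**Corollary 4.** Let $G=SL_n$ or $Sp_{2r}$, and suppose $X\neq\emptyset$. Each trivalent graph of genus $g$ with $m$ leaves determines a rational polytope $P$ with the following properties.

1. The dilate $tP$ has $\dim\mathcal V_{tk}(\Sigma,t\vec\lambda)$ lattice points, and $X$ degenerates flatly to the normal toric variety $X_P$.
2. Suppose $X$ is smooth, and give it a Kähler form in the class of its polarization. Then there is a continuous surjection $X\to X_P$ which maps a dense open set symplectomorphically onto the open torus orbit. That open set therefore carries a completely integrable system, which extends to a continuous surjection $X\to P$.

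Part 1 is new for $Sp_{2r}$. Part 2 applies to moduli of flat $SU(n)$-connections with generic rational holonomy. It gives higher-rank analogues of the toric structures of Jeffrey and Weitsman [JW].

### Method

Our degeneration resembles that of Hilgert, Manon and Martens [HMM]. They pass to leading terms repeatedly along a chain of subgroups, gaining a torus action at each step, and realize the result by a gradient-Hamiltonian flow, as we do in Corollary 4. We take leading terms one matrix row at a time, along $Sp_{2r}\supset Sp_{2r-2}\supset\cdots$ or $SL_n\supset SL_{n-1}\supset\cdots$, taking the level filtration first. Horospherical contraction at the nodes of a curve then gives every genus.

The difficulty is finite generation of the limit. We prove it with a criterion (Theorem 6) that combines Knutson's use of Frobenius traces and initial terms [K] with a Diophantine argument in the spirit of Ambro [A]. Our monomial order is a variant of those in [FFL]. In type A the minors $D_{p,q}$ below are frozen sections of [F], and related determinants occur in [LT]. Obstructions like that of Theorem 3 were found for Kronecker and plethysm coefficients in [BOR, KM].

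The cone $\mathcal C_0$ is computable by a finite algorithm, but we do not give a closed formula for its facets. Theorem 3 does not exclude non-normal toric degenerations.

## 2. Conformal blocks as polynomials

Let $U$ be the positive maximal unipotent subgroup. Write $u_\beta(t)=\exp(tX_\beta)$ for its root subgroups, and $u_i=u_{\alpha_i}$ for the simple ones. For $0\ne f\in\mathbb C[U]$ put
$$L_i(f)=\deg_t f(u_i(t)u),\qquad R_i(f)=\deg_t f(u\,u_i(t)),\qquad Z(f)=\deg_t f(u_\theta(t)u).$$
We say $f$ has weight $\gamma$ if $f(huh^{-1})=\gamma(h)f(u)$ for $h$ in the maximal torus. Write $\mu_i=\langle\mu,\alpha_i^\vee\rangle$. The following description is standard.

**Lemma 5.** The space $\mathcal V_k(\lambda,\mu^*,\nu^*)$ is isomorphic to the space of $f\in\mathbb C[U]$ of weight $\mu+\nu-\lambda$ with
$$L_i(f)\le\mu_i,\qquad R_i(f)\le\nu_i,\qquad Z(f)\le k-|\lambda|.$$
These isomorphisms respect multiplication.

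*Proof.* A highest weight vector $\psi\in V_\mu\otimes V_\nu$ of weight $\lambda$ is a $U$-invariant bilinear form on $V_\mu^*\times V_\nu^*$. Put $f(u)=\psi(v_{-\mu},uv_{-\nu})$, using lowest weight vectors. As a $\operatorname{Lie}U$-module, $V_\mu^*$ is generated by $v_{-\mu}$ with relations $X_{\alpha_i}^{\mu_i+1}v_{-\mu}=0$. Hence $\psi\mapsto f$ is a bijection onto the functions of the stated weight that satisfy the first two bounds.

Put $s=k-|\lambda|$. The third bound says that $(1\otimes X_\theta)^{s+1}\psi=0$. When $|\lambda|,|\mu|,|\nu|\le k$, this equation characterizes conformal blocks at the points $\infty,0,1$ [FSV].

It remains to see that a nonzero solution forces $|\mu|,|\nu|\le k$. Decompose both factors under the $\mathfrak{sl}_2$ of $\theta$. A nonzero component of $\psi$ in $V(p)\otimes V(q)$ is singular of weight $|\lambda|=p+q-2j$, with $0\le j\le p,q$. It is not killed by $(1\otimes X_\theta)^j$. So $j\le s$ and $p,q\le|\lambda|+j\le k$. A highest weight vector has nonzero components in both $v_\mu\otimes V_\nu$ and $V_\mu\otimes v_\nu$, so the values $p=|\mu|$ and $q=|\nu|$ each occur.

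Multiplication of conformal blocks is dual to the Cartan embeddings [M1, §2]. These send extremal vectors to tensor products of extremal vectors, which gives the last assertion. ∎

## 3. A finiteness criterion

Grade $\mathbb Q[x_1,\dots,x_N]$ by giving the variables positive degrees. Fix a monomial order, and let $\operatorname{in}f$ be the largest monomial of $f$. A *coordinate degree* is a function $f\mapsto\deg_{y_1}f$, where $y_1,\dots,y_N$ are homogeneous polynomials generating the ring.

Given coordinate degrees $d_1,\dots,d_m$, define the semigroup
$$\Gamma=\{(a,b)\in\mathbb Z^N\times\mathbb Z^m:\ \text{some } f\neq0\text{ has }\operatorname{in}f=x^a\text{ and }d_j(f)\le b_j\text{ for all }j\}.$$
We may take $f$ homogeneous and monic. So membership in $\Gamma$ is the solvability of a finite rational linear system, and it is the same over $\mathbb Q$ and $\mathbb C$.

Let $\mathcal C$ be the closed convex cone spanned by $\Gamma$, and put $\kappa=(1,\dots,1;\,2,\dots,2)$.

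**Theorem 6.** Suppose $\kappa\in\operatorname{int}\mathcal C$. Then $\mathcal C$ is rational polyhedral, and
$$\mathcal C\cap\mathbb Z^{N+m}=\Gamma,\qquad \operatorname{int}\mathcal C\cap\mathbb Z^{N+m}=\kappa+\Gamma.$$

*Proof.* **Step 1: a lattice point $w=(a,b)$ with $w+\kappa\in\operatorname{int}\mathcal C$ lies in $\Gamma$.**

The polynomials $1,x_1,\dots,x_N$ show that $\Gamma$ generates the lattice. Choose a finitely generated subsemigroup $\Gamma'\subset\Gamma$ which generates the lattice and whose cone has $w+\kappa$ in its interior. Such a semigroup contains all lattice points in some translate of its cone. Hence $p(w+\kappa)-\kappa\in\Gamma'$ for all large primes $p$.

Fix monic homogeneous polynomials representing the generators of $\Gamma'$. For large $p$, a product of them reduces to a homogeneous $F\in\mathbb F_p[x]$ with
$$\operatorname{in}F=x^{pa+(p-1)\mathbf 1},\qquad d_j(F)\le pb_j+2p-2.$$

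Define a linear map $\operatorname{Tr}$ on $\mathbb F_p[x]$ by $x^{pc+(p-1)\mathbf 1}\mapsto x^c$, with all other monomials sent to zero. This rule preserves the order of the surviving monomials. So $\operatorname{Tr}F$ is homogeneous with initial monomial $x^a$.

The map $\operatorname{Tr}$ is the Cartier operator on top forms, written in the basis $dx_1\wedge\dots\wedge dx_N$ [BK, §1.3]. A polynomial change of coordinates over $\mathbb F_p$ has constant Jacobian, so $\operatorname{Tr}$ has the same formula in every coordinate system. In the coordinates defining $d_j$, which reduce modulo large $p$, we get
$$d_j(\operatorname{Tr}F)\le\frac{pb_j+2p-2-(p-1)}p<b_j+1.$$
Thus the fixed linear system expressing $w\in\Gamma$ is solvable modulo all large primes. It is therefore solvable over $\mathbb Q$.

**Step 2: the two equalities.** They follow from Step 1 and the inclusion $\kappa+\mathcal C\subset\operatorname{int}\mathcal C$.

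**Step 3: polyhedrality.** A full-dimensional closed convex set is the intersection of its supporting half-spaces at boundary points where the supporting hyperplane is unique [R, Theorem 18.8]. Let $z$ be such a point of $\mathcal C$, with half-space $\ell\ge0$, normalized by $\ell(\kappa)=1$. We claim $\ell$ is integral.

If not, subtracting a multiple of $\kappa$ from a suitable lattice point gives a lattice point $w$ with $0<\ell(w)<1$. Uniqueness of the hyperplane gives $\{\ell>0\}=\operatorname{int}\mathcal C+\mathbb Rz$. So for all large $T$, the cone contains a ball of fixed radius around $w+Tz$.

By Dirichlet's theorem there are arbitrarily large $T$ for which $Tz$ is arbitrarily close to a lattice point $z'$. Then $w+z'$ is an interior lattice point with $\ell(w+z')<1$. But Step 2 gives $\ell\ge1$ on all interior lattice points. This proves the claim.

The set $\{\ell\in\mathcal C^\vee:\ell(\kappa)=1\}$ is compact, since $\kappa$ is interior. So it contains finitely many integral functionals. ∎

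The proof is effective. Search for finitely many elements of $\Gamma$ whose cone has $\kappa$ in its interior. They confine the facet normals to an explicit finite set, leaving finitely many candidate cones. Then $\mathcal C$ is the largest candidate whose integral generators lie in $\Gamma$.

## 4. Types A and C

Let $G=SL_n$ with rank $r=n-1$, or $G=Sp_n$ with $n=2r$. Put $i'=n+1-i$. In type C the symplectic form pairs $e_i$ with $e_{i'}$.

The group $U$ consists of the upper unitriangular matrices $u=(x_{ij})$ in $G$. Put $n_i=n$ in type A and $n_i=i'$ in type C. The entries $x_{ij}$ with $i<j\le n_i$ are polynomial coordinates on $U$, one for each positive root. Grade them by height. Writing $U$ as a product of root subgroups in suitable orders shows that $L_i,R_i,Z$ are coordinate degrees. They define a semigroup $\Gamma$ of tuples $(a,\mu,\nu,s)$ and a cone $\mathcal C$, once we fix an order.

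Delete the first row and column, and in type C also the last. This gives a surjection $U\to U'$ onto the corresponding group of rank $r-1$. The entries of the remaining block lie in $\mathbb Q[U']$, the ring generated by the coordinates in rows $\ge2$.

### The order

Compare monomials by their row 1 parts, then by their row 2 parts, and so on. Within row $i$, first compare the exponent of $x_{i,n_i}$. Break ties by the degree reverse lexicographic order with $x_{i,i+1}\prec\dots\prec x_{i,n_i-1}$.

Since $u_\theta(t)$ translates $x_{1n}$ and fixes the other coordinates,
$$Z(f)\text{ is the exponent of }x_{1n}\text{ in }\operatorname{in}f.\tag{1}$$

Every coordinate satisfies $\operatorname{in}\big((u^{-1})_{ij}\big)=x_{ij}$. This follows from
$$(u^{-1})_{ij}=-x_{ij}-\sum_{i<l<j}x_{il}(u^{-1})_{lj},$$
except for $j=i'$ in type C, where $(u^{-1})_{ii'}=-x_{ii'}$. So inversion preserves all initial monomials. It exchanges $L_i$ with $R_i$, and hence $\Gamma$ is symmetric in $\mu$ and $\nu$.

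### Minors

Let $\xi_1,\dots,\xi_n$ be the rows of $u$. For an $h$-vector $\Omega$, let $[\Omega]$ be its coefficient of $e_1\wedge\dots\wedge e_h$. This coefficient is unchanged by the right action of $U$. For $1\le p\le q\le r$ and $\max(1,p+q+1-n)\le b\le p+1$, put
$$\Omega(b,p,q)=\xi_b\wedge\dots\wedge\xi_p\wedge e_1\wedge\dots\wedge e_q.$$
Up to sign, $f=[\Omega(b,p,q)]$ is the minor on rows $b,\dots,p$ and columns $q+1,\dots,p+q+1-b$. It satisfies
$$\operatorname{in}f=\prod_{i=b}^p x_{i,p+q+1-i},\qquad L_i(f)\le\delta_{ip},\qquad R_i(f)\le\delta_{iq}.\tag{2}$$

For the first formula, expand along row $b$ and induct. The lower rows involve no coordinate of row $b$, unless we are in type C and the last column is $b'$. In that case $x_{bb'}$ occurs only in the corner entry, and its exponent is compared first.

For the bounds, left multiplication by $u_i(t)$ changes $\xi_b\wedge\dots\wedge\xi_p$ only if $i=p$, and then linearly in $t$. Right multiplication amounts to applying $u_i(-t)$ to $e_1\wedge\dots\wedge e_q$. This changes it only if $i=q$, again linearly.

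Let $I$ be the set of pairs $(p,q)$ with $1\le p\le q\le r$ and $q\le p+1$. On $I$, the sum $p+q$ takes each value $2,\dots,2r$ once. For $(p,q)\in I$ let $D_{p,q}=[\Omega(b,p,q)]$ with the least allowed $b$. Its initial monomial is the product of all coordinates with $i+j=p+q+1$.

Let $\gamma_{p,q}\in\Gamma$ consist of this exponent followed by $(\omega_p,\omega_q,Z(D_{p,q}))$, where the $\omega_i$ are the fundamental weights. By (1) and (2),
$$\kappa=\sum_{(p,q)\in I}\gamma_{p,q}+(0,\omega_r,0,0)+(0,0,\omega_1,0)+(0,0,0,1).\tag{3}$$

**Proposition 7.** The point $\kappa$ is interior to $\mathcal C$.

*Proof.* We show by induction on $r$ that any $\ell\in\mathcal C^\vee$ with $\ell(\kappa)=0$ is zero. The cone $\mathcal C^\vee$ is pointed, so we may add to $\ell$ its image under $\mu\leftrightarrow\nu$. Thus assume
$$\ell(a,\mu,\nu,s)=\sum_iA_i(\mu_i+\nu_i)+cs-\sum m_{ij}a_{ij}.$$
Write $m(f)=\sum m_{ij}a_{ij}$ when $\operatorname{in}f=x^a$. The functional $\ell$ vanishes on each summand of (3). Hence $A_1=A_r=c=0$ and $m(D_{p,q})=A_p+A_q$. For $(p,q)\in I$ this gives:
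$$\text{if }L_i(f)\le\delta_{ip}\text{ and }R_i(f)\le\delta_{iq}\text{ for all }i\ge2,\text{ then }m(f)\le m(D_{p,q}).\tag{4}$$

We claim that $m_{1j}=0$ for $2\le j\le n$. Applying (4) to $[\Omega(2,p,q)]$ with $p+q=j$ gives $m_{1j}\ge0$. Since $x_{1,r+1}=\pm[\Omega(1,1,r)]$, we also have $m_{1,r+1}\le A_1+A_r=0$.

For the other upper bounds put $v=\xi_1-e_1$. For $i\ge2$, left multiplication by $u_i(t)$ fixes $v$, and right multiplication sends it to $v\,u_i(t)$.

*Type A.* Let $2\le b\le n-1$. Choose $(p,q)\in I$ with $p+q+1=n+b$; then $b\le p$. Write $v=\sum_{j\ge2}c_j\xi_j$ and put
$$\eta=\sum_{j=2}^bc_j\xi_j,\qquad f=[\eta\wedge\Omega(b+1,p,q)].$$
For $i\ge2$, left multiplication by $u_i(t)$ adds $\delta_{ib}\,tc_b\,\xi_{b+1}$ to $\eta$, and right multiplication sends $\eta$ to $\eta\,u_i(t)$. So the proof of (2) shows that (4) applies to $f$.

Each $c_j-x_{1j}$ is a linear combination over $\mathbb Q[U']$ of the $x_{1l}$ with $l<j$. Hence $\operatorname{in}f=x_{1b}\operatorname{in}D_{p,q}$, and $m_{1b}\le0$.

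*Type C.* Let $\iota$ be contraction with $v$ by the symplectic form. Then $\iota e_j=\pm x_{1j'}$ for $j<n$, and $\iota e_n=0$. Let $\Omega=\Omega(b,p,q)$ have degree $h$. The proof of (2) shows that (4) applies to
$$f=[\iota\Omega]=\sum_{j=h}^{n-1}\pm x_{1j'}\,\Omega_{1,\dots,h-1,j},$$
where subscripts denote coefficients of $\Omega$.

First take $b=1$ and $r+1\le h=p+q\le n-1$. Then $f$ is a quadratic form in $x_{12},\dots,x_{1,n-1}$ over $\mathbb Q[U']$. The term $j=h$ is $\pm x_{1h'}D_{p,q}$, whose leading row 1 part is $x_{1h'}x_{1h}$. Every other term contains a variable $x_{1j'}$ with $j'<h'<h$, so it is smaller in the reverse lexicographic order. Thus $\operatorname{in}f=x_{1h'}\operatorname{in}D_{p,q}$. This gives $m_{1j}\le0$ for $2\le j\le r$.

Next take $b=2$ and $1\le h=p+q-1\le r-1$. The displayed coefficients of $\Omega$ now lie in $\mathbb Q[U']$, so
$$\operatorname{in}f=x_{1h'}\operatorname{in}D_{p,q}/x_{1,h+1}.$$
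Thus $m_{1h'}\le m_{1,h+1}\le0$. This covers $r+2\le h'\le n$ and proves the claim.

Now $\ell$ involves none of $a_{1j},\mu_1,\nu_1,s$. If $r=1$ it is zero. Otherwise, pullback from $U'$ preserves initial monomials and the degrees $L_i,R_i$ for $i\ge2$. So $\ell$ defines a nonnegative functional on the cone for $U'$, which vanishes at the point $\kappa$ of that cone. By induction $\ell=0$. ∎

**Proof of Theorem 2.** By Theorem 6 and Proposition 7, $\Gamma$ is the set of lattice points of the rational polyhedral cone $\mathcal C$. By (1),
$$\mathcal C=\{(a,\mu,\nu,s):(a,\mu,\nu)\in\mathcal C_0,\ s\ge a_\theta\},$$
where $\mathcal C_0$ is the projection of $\mathcal C$. The dimension of a space of polynomials is the number of its initial monomials. So Lemma 5 gives the counting formula.

Lemma 5 also identifies the initial algebra of $\mathcal V_{0,3}$ with $\mathbb C[\Gamma]$. This algebra is normal and finitely generated. A finitely generated initial algebra is the limit under a single weight vector, and so is a flat degeneration [CHV]. The canonical module of $\mathbb C[\Gamma]$ is spanned by the interior lattice points $\kappa+\Gamma$, so the algebra is Gorenstein. ∎

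## 5. All other types

Let $G$ be as in Theorem 3. Then $\alpha$ is long and $\theta$ is its fundamental weight. Put $\beta=\theta-\alpha$. The roots $\pm\alpha,\pm\beta,\pm\theta$ define a subalgebra $\mathfrak{sl}_3\subset\mathfrak g$, with $X_\alpha=E_{12}$, $X_\beta=E_{23}$ and $X_\theta=E_{13}$.

Grade $\mathfrak g=\mathfrak g_{-2}\oplus\dots\oplus\mathfrak g_2$ by $\theta^\vee$. Let $M$ be the centralizer of $\theta^\vee$, let $M_0\subset M$ be the centralizer of $\alpha^\vee$, and put $U_M=U\cap M$. Since $\alpha$ and $\beta$ are long and $\alpha^\vee+\beta^\vee=\theta^\vee$, the eigenspaces of $\alpha^\vee$ give
$$\mathfrak g_1=\mathfrak g_\alpha\oplus J_1\oplus J\oplus\mathfrak g_\beta,$$
with eigenvalues $2,1,0,-1$.

Also $\operatorname{Lie}U_M=\mathfrak n\oplus\operatorname{Lie}(U\cap M_0)$, where $\mathfrak n$ has $\alpha^\vee$-eigenvalue $-1$ and is abelian. The $\mathfrak{sl}_2$ of $\alpha$ shows that $[\mathfrak n,X_\alpha]=J_1$.

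Let $\mathcal O=G\cdot E_{31}$ be the minimal nilpotent orbit. For $Y\in\mathfrak g$, let $(Y_{ij})$ be its orthogonal projection to $\mathfrak{sl}_3$. Put
$$y_0=Y_{31},\quad y_1=Y_{32},\quad y_2=Y_{12},\quad y_3=Y_{11}-Y_{33},\quad y_4=Y_{13}.$$

**Lemma 8.** The image of $(y_0,\dots,y_4):\mathcal O\to\mathbb C^5$ contains the set where $K=y_1^2y_4+y_1y_2y_3-y_0y_2^2$ is nonzero.

*Proof.* The vector $X_\alpha$ generates $\mathfrak g_1$ under $\operatorname{Lie}U_M$ and is killed by $\operatorname{Lie}(U\cap M_0)$. So it generates $\mathfrak g_1$ under the abelian algebra $\mathfrak n$. By polarization, some $x\in\mathfrak n$ has $(\operatorname{ad}x)^3X_\alpha\ne0$.

Then $\exp(\operatorname{ad}x)X_\alpha\in\mathcal O$ projects to $E_{12}+cE_{23}$ with $c\ne0$. The projection is $SL_3$-equivariant and $E_{12}\in\mathcal O$. So the projection of $\mathcal O$ contains every nonzero nilpotent matrix. Consider
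$$\begin{pmatrix}y_3&y_2&y_4\\ *&-y_3&*\\ y_0&y_1&0\end{pmatrix}.$$
Nilpotency imposes two affine-linear equations on the starred entries, and their determinant is $\pm K$. ∎

Regard the $y_i$ as functions on $U$ through $Y=u\cdot E_{31}$. Then $y_0=1$, and $y_1,\dots,y_4$ have weights $\alpha,\ \alpha+\theta,\ \theta,\ 2\theta$. These four functions are algebraically independent, by Lemma 8 and the density of $\mathbb C^*U\cdot E_{31}$ in $\mathcal O$.

Let $S\subset\mathbb C[U]$ be spanned by the functions of weight in $\mathbb Z\alpha+\mathbb Z\theta$ which are invariant under left and right multiplication by $U_M$. The $y_i$ lie in $S$, since $U_M$ fixes $E_{13},E_{23},E_{21},\theta^\vee$ and $E_{31}$.

**Lemma 9.** We have $S=\mathbb C[y_1,y_2,y_3,y_4]$, and $R_\alpha$ is the total degree in these variables. Moreover:
$$u\mapsto u_\theta(t)u\quad\text{gives}\quad (y_1,\ y_2+ty_1,\ y_3+2t,\ y_4-ty_3-t^2),$$
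$$u\mapsto u^{-1}\quad\text{gives}\quad(-y_1,\ y_1y_3-y_2,\ -y_3,\ y_4).$$

*Proof.* A function $f\in S$ is determined by $f\circ\exp$ on $\mathfrak g_1\oplus\mathfrak g_2$, which is $U_M$-invariant. When the $\mathfrak g_\alpha$-component is nonzero, $\exp\mathfrak n$ can remove the $J_1$-component. So $f$ is determined by its values on the slice
$$\exp(aX_\alpha+\zeta+bX_\beta+cX_\theta),\qquad\zeta\in J.$$

Suppose $f$ is a weight vector. Then $f\circ\exp$ is a highest weight vector whose weight is orthogonal to the roots of $M_0$. It is therefore an $M_0$-semi-invariant. So is the coefficient of each monomial in $a,b,c$, as a polynomial on $J$. The weight of that coefficient lies in $\mathbb Z\alpha+\mathbb Z\beta$ and is orthogonal to $\alpha$. Hence the weight is $j(\alpha+2\beta)$ for some $j\ge0$, and the degree is $3j$.

By Vinberg's theorem [V], the degree zero group of a $\mathbb Z$-graded reductive Lie algebra has a dense orbit in degree one. Applied to the centralizer of $\alpha^\vee$, it gives a dense $M_0$-orbit in $J$. So semi-invariants of equal weight are proportional.

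Comparing weights, and computing in $SL_3$ at $\zeta=0$, gives on the slice
$$y_1=-a,\qquad y_2=-a\Big(c+\frac{ab}2\Big),\qquad y_3=2c,\qquad y_4=\frac{a^2b^2}4-c^2+a\,\mathcal N(\zeta).$$
Here $\mathcal N$ is a cubic semi-invariant of weight $\alpha+2\beta$. It is nonzero because $y_1,\dots,y_4$ are algebraically independent. Thus restriction embeds $S$ in $\mathbb C[a,b,c,\mathcal N]$, and so $S\subset\mathbb C[y_1^{\pm1},y_2,y_3,y_4]$. Negating $a,b,c,\zeta$ gives the inversion formula. The formula for $u_\theta(t)$ is conjugation by $1+tE_{13}$.

Now let $f\in S$ have $R_\alpha(f)\le d$. As in Lemma 5, $f$ is a matrix coefficient of the lowest weight vector $E_{31}^{\otimes d}\in V_{d\theta}$. So $f(u)=F(u\cdot E_{31})$ for a form $F$ of degree $d$ on $\mathfrak g$. Clearing denominators and homogenizing gives
$$y_0^iy_1^jF=Q(y_0,\dots,y_4)\quad\text{on }\mathcal O$$
for a form $Q$. Neither $y_0$ nor $y_1$ divides $K$. So if $i>0$, Lemma 8 shows that $Q$ vanishes on a dense subset of the hyperplane $y_0=0$, and we can cancel $y_0$. The same holds for $y_1$.

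Hence $f$ is a polynomial of degree at most $d$ in $y_1,\dots,y_4$. The converse holds since $R_\alpha(y_i)\le1$. ∎

**Proof of Theorem 3.** By Lemma 5 we must count the $f\in S$ of weight $2t\alpha+5t\theta$ with
$$L_\alpha(f)\le6t,\qquad R_\alpha(f)\le5t,\qquad Z(f)\le2t.$$
Substitute $y_2=\sigma y_1$, $y_3=\xi+\eta$ and $y_4=-\xi\eta$. The elements of this weight are the functions $f=y_1^{2t}H(\sigma,\xi,\eta)$, where $H$ is a form of degree $5t$, symmetric in $\xi,\eta$, with $\deg_\sigma H\le2t$.

The total degree of a symmetric polynomial in the elementary symmetric functions equals its degree in one variable. So Lemma 9 gives $R_\alpha(f)=2t+\deg_\xi H$.

The group $u_\theta$ translates $(\sigma,\xi,\eta)$ along $(1,1,1)$. So $Z(f)$ is the degree of $H$ in that direction.

Inversion acts by $(\sigma,\xi,\eta)\mapsto(\sigma-\xi-\eta,-\xi,-\eta)$. So $L_\alpha(f)-2t$ is the degree of $H$ in the direction $(1,1,0)$.

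The degree of $H$ in a direction is $5t$ minus its multiplicity at the corresponding point of $\mathbb P^2$. The conditions on the symmetric form $H$ are therefore these:

| Points | Multiplicity at least |
|---|---|
| $(1:0:0),\ (1:1:1)$ | $3t$ |
| $(0:1:0),\ (0:0:1)$ | $2t$ |
| $(1:1:0),\ (1:0:1)$ | $t$ |

The line $\xi=\eta$ contains exactly the first two points. Applying Bézout's theorem $t$ times gives $H=(\xi-\eta)^tH_1$. The form $H_1$ has degree $4t$ and multiplicity at least $2t$ at the first four points.

These four points are in general position. They are the base points of the pencil spanned by
$$Q_1=\xi(\sigma-\eta),\qquad Q_2=\eta(\sigma-\xi).$$
On their blow-up, $H_1$ is a section of $2t$ times the fibre class of the pencil. So it is a form of degree $2t$ in $Q_1,Q_2$.

At $(1:1:0)$, the conic $Q_2$ has a double point and $Q_1\neq0$. At $(1:0:1)$ the roles are reversed. The last two conditions thus say that $(Q_1Q_2)^{\lceil t/2\rceil}$ divides $H_1$. The solutions are exactly
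$$H=(\xi-\eta)^t(Q_1Q_2)^{\lceil t/2\rceil}B(Q_1,Q_2),$$
where $B$ is a binary form of degree $2\lfloor t/2\rfloor$ with $B(Q_2,Q_1)=(-1)^tB(Q_1,Q_2)$. This space has dimension $t/2+1$ for even $t$ and $(t-1)/2$ for odd $t$.

Finally, suppose a convex set $P$ had these numbers of lattice points in its dilates. Then $P,2P,3P,6P$ would contain $0,2,1,4$ lattice points. Let $a,b$ be those of $2P$, and $c$ that of $3P$. The lattice points of $6P$ must be
$$3a,\quad 2a+b,\quad a+2b,\quad 3b.$$
The point $2c$ is one of them. After exchanging $a$ and $b$ if necessary, $2c=3a$ or $2c=2a+b$. Then $c-a$ equals $a/2$ or $b/2$, so it is a lattice point of $P$. This is a contradiction. ∎

A polyhedral fusion rule would supply such a $P$ as a slice of its cone. This completes the proof of Theorem 1.

## 6. Higher genus and the contraction map

We use two results of Manon [M1, §1]. First, conformal blocks form a flat sheaf of graded algebras on $\overline{\mathcal M}_{g,m}$. Second, let $\Sigma_0$ be the nodal curve of a trivalent graph, and filter its algebra by the highest weights at the nodes. The associated graded algebra is the part of $\bigotimes_v\mathcal V_{0,3}$ in which all vertices have the same level and the two weights on each internal edge are dual. This is horospherical contraction at the nodes.

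**Proof of Corollary 4.** (1) Take initial terms in each factor $\mathcal V_{0,3}$. The matching conditions are linear, so they cut out a rational polyhedral cone in $\prod_v\mathcal C$. By Theorem 2 the limit is the algebra of its lattice points.

Let $P$ be the slice of this cone at $(\vec\lambda,k)$. It is bounded, because the only lattice point of level zero is the origin. Each step preserves the dimensions of graded pieces, which gives the count.

To obtain a single family, choose a family of stable curves over a smooth irreducible curve with $\Sigma$ and $\Sigma_0$ as fibres. Restrict all algebras to the ray of $(\vec\lambda,k)$. Pass to a Veronese degree in which the algebras of $\Sigma$, of $\Sigma_0$ and of the two subsequent limits are generated in degree one. The subalgebra generated in degree one over the base is flat, and by Nakayama's lemma it has the right fibres at $\Sigma$ and $\Sigma_0$.

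The two subsequent limits are limits under one-parameter groups of projective transformations. So $X$ and $X_P$ lie in one irreducible subvariety of a Hilbert scheme, namely the closure of the projective translates of this family. Normalizing an irreducible curve through both points gives the required flat family.

(2) If $X$ is smooth, all but finitely many fibres of this family are smooth. Use a suitably scaled Fubini–Study form that is invariant under the compact torus of $X_P$. By Moser's theorem, all smooth fibres are symplectomorphic to $X$ with its given form.

Let $\tau$ be a local parameter on the base at the toric fibre $X_0=X_P$. As in [HK, HMM], use the product Kähler metric and follow the vector field
$$-\nabla\operatorname{Re}\tau\,\big/\,\|\nabla\operatorname{Re}\tau\|^2.$$
Its flow gives symplectomorphisms $X_\varepsilon\to X_s$ for $0<s\le\varepsilon$.

The Łojasiewicz inequality on singular spaces [KP] gives $\|\nabla\operatorname{Re}\tau\|\ge cs^{\delta}$ on $X_s$, for constants $c>0$ and $\delta<1$. The speed is therefore integrable. So these maps converge uniformly to a continuous map $\Psi:X_\varepsilon\to X_0$.

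The family is smooth along the open torus orbit of $X_0$, and the fibres $X_s$ are smooth and compact. Hence the reverse flow embeds that orbit symplectically as an open subset of $X_\varepsilon$, on which $\Psi$ is its inverse. The two fibres have the same degree and so the same volume. This open subset is therefore dense. The image of $\Psi$ is compact and contains the open orbit, so $\Psi$ is surjective. Composing with the toric moment map gives the integrable system. ∎
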